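\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H^2}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Schr\"odinger maps on the hyperbolic plane]
{The Cauchy problem for Schr\"odinger maps of small energy on the hyperbolic plane}
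\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Schr\"odinger map of small energy from the hyperbolic plane into a closed K\"ahler manifold exists for all time, and that it splits in the energy space into a harmonic map and a free wave as $t\to\pm\infty$. No symmetry is assumed, and only the energy, which is the critical quantity, has to be small. In particular, all harmonic maps of small energy are asymptotically stable in the energy space. Following the work of Lawrie, Oh and Shahshahani on wave maps, we use the caloric gauge to reduce the problem to a \emph{scalar} equation. That equation loses a derivative. We recover it with a gauge invariant bilinear estimate, which comes from the convexity of the distance function on $\Hp\times\Hp$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Hp$ be the hyperbolic plane of curvature $-1$. Let $(\NN,g,J)$ be a closed K\"ahler manifold of complex dimension $n$, isometrically embedded in $\R^L$. The energy and the tension field of a map $u:\Hp\to\NN$ are
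\[
E(u)=\frac12\int_{\Hp}|du|^2,\qquad \tau(u)=D^a\p_au,
\]
where $D$ is the connection induced on $u^*T\NN$. A \emph{Schr\"odinger map} is a solution of the Hamiltonian flow of $E$,
\begin{equation}\label{sm}
\p_tu=J\tau(u),\qquad u|_{t=0}=u_0 .
\end{equation}
The energy is conserved. In two dimensions it is also invariant under the Euclidean scaling that governs small scales, so \eqref{sm} is energy critical.

We take data in the class
\[
\XX=\{u\in C^\infty(\Hp;\NN): D^kdu\in L^2\text{ for all }k\ge0\}.
\]
No limit at infinity is prescribed. This matters, because $\Hp$ is conformal to the unit disc and therefore carries nonconstant harmonic maps of arbitrarily small energy. These are stationary solutions of \eqref{sm}. By a \emph{unitary frame} along a map $Q$ we mean a smooth family of complex linear isometries $\C^n\to T_{Q(x)}\NN\subset\R^L$.

Our main result is the following.

\begin{thm}\label{t:main}
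There is $\eps_0=\eps_0(\NN)>0$ with the following property. If $u_0\in\XX$ and $\eps:=\|du_0\|_{L^2}\le\eps_0$, then \eqref{sm} has a unique global smooth solution, with $u-u_0\in C^1(\R;H^k)$ for all $k$. There is a harmonic map $Q$ with $E(Q)\le E(u_0)$ and $u_0-Q\in L^2$ such that
\begin{equation}\label{L4}
\|du-dQ\|_{L^4(\R\times\Hp)}\lesssim\eps .
\end{equation}
Moreover, there are a unitary frame $e_\infty$ along $Q$ and $\varphi_\pm\in H^1(\Hp;\C^n)$ such that
\begin{equation}\label{scat}
\|u(t)-Q\|_{L^\infty}+\|u(t)-Q-e_\infty\, e^{it\De}\varphi_\pm\|_{H^1}\to0
\quad\text{as }t\to\pm\infty .
\end{equation}
\end{thm}

\begin{cor}\label{c:stab}
There is $\eps_1=\eps_1(\NN)>0$ with the following property. Let $Q:\Hp\to\NN$ be a harmonic map with $\|dQ\|_{L^2}\le\eps_1$, and let $u_0\in\XX$ satisfy $\|u_0-Q\|_{H^1}\le\eps_1$. Then the solution of \eqref{sm} is global,
\[
\sup_{t\in\R}\|u(t)-Q\|_{H^1}\lesssim\|u_0-Q\|_{H^1},
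\]
and \eqref{scat} holds with this $Q$.
\end{cor}

\begin{rem}
Since $\Hp$ is simply connected, global regularity also holds for every K\"ahler target that covers a closed one. This includes the target $\Hp$.
\end{rem}

\begin{rem}
Theorem~\ref{t:main} concerns smooth solutions, whose higher norms may be arbitrarily large. We do not study the extension of the flow to rough data of finite energy. We also do not treat harmonic maps of large energy.
\end{rem}

\subsection{Main ideas}

\subsubsection*{A scalar unknown}
The differential $du$ solves a Schr\"odinger equation whose principal part is the Hodge Laplacian on $1$-forms. On $\Hp$ this operator has an infinite dimensional $L^2$ kernel, so the equation is not dispersive. Lawrie, Oh and Shahshahani \cite{LOS} met the problem of tensorial equations for wave maps on $\mathbb H^d$, $d\ge4$. Their solution is the starting point of this paper. One runs the harmonic map heat flow from $u(t)$ in an auxiliary time $s$, and takes as the unknown the field $\psi_s=\p_su$. It carries no domain index, and it plays the role of the part of $u$ at frequency $s^{-1/2}$. In Tao's caloric gauge \cite{Tao}, the differential and the connection are recovered from $\psi_s$ by integrating from $s=\infty$. For example,
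\begin{equation}\label{intro-A}
A_a(s)=A_a^\infty-\int_s^\infty R(\p_\s u,\p_au)\,d\s .
\end{equation}

\subsubsection*{The magnetic term}
In the setting of \cite{LOS}, Strichartz estimates control the whole nonlinearity. For \eqref{sm} they do not, since the term $A\cdot\na\psi_s$ loses a derivative. On $\R^2$, Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} regain it using directional local smoothing and maximal function spaces, combined with Galilean boosts. That construction depends on the linear structure of $\R^2$. We proceed in two steps instead.

The first step uses no gauge. We apply a Morawetz identity on $\Hp\times\Hp$ to the tensor product of two solutions of covariant Schr\"odinger equations. The weight is an explicit smoothing of the distance, and it is convex because the curvature is negative. The connection enters only through its curvature, which is controlled by Strichartz norms. The result is a bilinear $L^2$ estimate that gains half a derivative.

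The second step uses the gauge. We pair the equation for $\psi_s$ with a solution of the scalar equation. By \eqref{intro-A}, $A(s)$ is a superposition of products of two factors, both of frequency at most $s^{-1/2}$. We put one factor with $\psi_s$ and the other with the scalar solution. The two half derivatives compensate exactly for the loss, and the remaining sum over scales is bounded by the energy. The limit connection $A^\infty$ is handled by a Morawetz identity with a fixed center.

\subsection{History and motivation}

The local theory for Schr\"odinger maps into K\"ahler manifolds is due to Ding and Wang \cite{DW} and McGahagan \cite{McG}. On $\R^2$, small energy solutions were shown to be global under symmetry by Chang, Shatah and Uhlenbeck \cite{CSU}. The symmetry was removed in \cite{BIKT} for the target $\mathbb S^2$, and by Li \cite{Li1} for closed K\"ahler targets. See \cite{Be,ZZ} for recent work on the Euclidean critical theory. Solutions of large energy can blow up \cite{MRR,Pe}.

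Three works on $\Hp$ are closest to ours. Huang, Wang and Zhao \cite{HWZ} proved global existence for \emph{equivariant} maps into $\mathbb S^2$ that are small in $H^1$. Lawrie, L\"uhrmann, Oh and Shahshahani \cite{LLOS} brought the caloric gauge to \eqref{sm} on $\Hp$. They proved the asymptotic stability of linearly stable equivariant harmonic maps under perturbations without symmetry. Li \cite{Li2} proved asymptotic stability for holomorphic maps into nonpositively curved surfaces and for a class of small harmonic maps into K\"ahler manifolds, with a resolution of the type \eqref{scat}. The papers \cite{LLOS,Li2} cover some large harmonic maps, which we do not. However, they require the perturbation to be small in a norm stronger than the energy norm. To our knowledge, global regularity under smallness of the energy alone was open on $\Hp$, even for data that are constant outside a compact set.

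Several of our tools have Euclidean precedents. Interaction Morawetz estimates were introduced in \cite{CKSTT}. Their tensor product form and their use for bilinear estimates are due to \cite{CGT,PV}. Smith \cite{Sm} and Dodson and Smith \cite{DS} adapted them to Schr\"odinger maps on $\R^2$ in the caloric gauge. Closing a bootstrap with such bilinear estimates together with Strichartz norms is also a theme of \cite{IT,ZZ}. One-particle Morawetz estimates on hyperbolic space appear in \cite{IS}. The main new ingredients here are the estimate on $\Hp\times\Hp$ in Proposition~\ref{p:bil}, and an arrangement of the argument that needs no frequency projections other than the heat flow.

\section{Geometric and analytic preliminaries}

\subsection{Notation}
Implicit constants depend only on $\NN$ and its embedding, unless a subscript says otherwise. The constant $\eps_0$ will be decreased finitely many times. We write $d(x,y)$ for the distance on $\Hp$, $\De$ for the scalar Laplacian, and $\De_D=D^aD_a$. Without an index, $D$ and $\na$ denote spatial derivatives. We write $\psi=du$, with components $\psi_a$, and $\psi_t=\p_tu$, $\psi_s=\p_su$. For any two of the variables,
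\[
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad F_{\alpha\beta}:=[D_\alpha,D_\beta]=R(\psi_\alpha,\psi_\beta)\ \text{ on sections of }u^*T\NN,
\]
where $R$ is the curvature tensor of $\NN$. Since $J$ is parallel, $u^*T\NN$ is a Hermitian bundle with a unitary connection, and we often write $i$ for $J$. Averages are denoted by $\avg$. The symbol $\iint$ without a domain denotes integration in $(t,x)$.

\subsection{Function spaces}
Fix $\de=1/40$ and $q=80$. On $I\times\Hp$, with $I$ a time interval, we use
\begin{gather*}
X=L^4_tL^4_x\cap L^2_tL^4_x,\qquad Y=L^4_tL^4_x+L^\infty_tL^4_x,\\
N=L^{4/3}_tL^{4/3}_x+L^2_tL^{4/3}_x,\qquad S=L^\infty_tL^2_x\cap X\cap L^2_tL^q_x .
\end{gather*}
We have $X\subset Y$, and H\"older's inequality gives
\begin{equation}\label{holder}
\|f_1f_2f_3\|_N\lesssim\|f_1\|_Y\|f_2\|_Y\|f_3\|_X,\qquad \iint|f_1f_2|\lesssim\|f_1\|_N\|f_2\|_X .
\end{equation}

\subsection{The scalar linear flows}
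Call $(r,p)$ \emph{admissible} if $(r,p)=(\infty,2)$, or if $2\le r<\infty$, $2<p<\infty$ and $\frac1r+\frac1p\ge\frac12$. The four pairs in the definition of $S$ are admissible.

\begin{thm}[Anker and Pierfelice \cite{AP}]\label{t:str}
If $(r,p)$ and $(\tilde r,\tilde p)$ are admissible and $t_0\in I$, then, uniformly in $I$,
\[
\|\varphi\|_{L^r_tL^p_x}\lesssim\|\varphi(t_0)\|_{L^2}+\|(\p_t-i\De)\varphi\|_{L^{\tilde r'}_tL^{\tilde p'}_x}.
\]
Moreover, $\|e^{it\De}\|_{L^{4/3}\to L^4}\lesssim|t|^{-3/2}$ for $|t|\ge1$.
\end{thm}

By density, $\|e^{it\De}\varphi\|_{L^4}\to0$ as $|t|\to\infty$ for every $\varphi\in H^1$.

The heat semigroup is positive and contracts every $L^p$. The spectral gap $-\De\ge\frac14$ and the standard heat kernel bounds \cite{Da} give
\begin{equation}\label{heat}
\begin{gathered}
\|e^{s\De}\|_{L^p\to L^p}\le e^{-3s/16}\quad(\tfrac43\le p\le4),\qquad
\|e^{s\De}\|_{L^1\to L^4}\lesssim s^{-3/4}e^{-s/8},\\
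\|\na e^{s\De}\|_{L^p\to L^p}\lesssim s^{-1/2}\quad(2\le p\le q,\ s\le1).
\end{gathered}
\end{equation}

\subsection{Covariant energy estimates and the local theory}
Let $\p_tu=\zeta\tau(u)$, where $\zeta=1$ or $\zeta=\nu+J$ with $0\le\nu\le1$. Then
\[
D_t\psi_a=\zeta\big(\De_D\psi_a+\psi_a+R(\psi_a,\psi^b)\psi_b\big).
\]
Commuting with $D^k$ gives
\begin{equation}\label{Dk}
|(D_t-\zeta\De_D)D^k\psi|\lesssim_k|D^k\psi|+\sum_{m=0}^k\ \sum_{k_1+\dots+k_{m+3}=k-m}\ \prod_j|D^{k_j}\psi| .
\end{equation}
Write $E_k=\|D^k\psi\|_{L^2}$. The Gagliardo--Nirenberg inequalities
\begin{align}
\|D^j\psi\|_{L^p}&\lesssim E_0^{1-\gamma}E_k^\gamma,&&\gamma k=j+1-\tfrac2p<k,\quad 2\le p\le\infty,\label{gn1}\\
\|D^j\psi\|_{L^{2k/j}}&\lesssim\|\psi\|_{L^\infty}^{1-j/k}E_k^{j/k},&&0\le j\le k,\label{gn2}
\end{align}
hold with constants independent of the connection. They follow from integration by parts, Kato's inequality and the scalar Sobolev inequalities; see \cite{DW} and \cite[\S12]{Ha}.

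\begin{prop}\label{p:lwp}
For $u_0\in\XX$ with $\|du_0\|_{L^2}\le1$, \eqref{sm} has a unique maximal solution on an open interval $I\ni0$ with $u-u_0\in C^1(I;H^k)$ for all $k$. It conserves the energy. If $T=\sup I<\infty$, then $\int_0^T\|du\|_{L^\infty}^2\,dt=\infty$.
\end{prop}

\begin{proof}
This is the classical local theory. We recall the estimate on which it rests. Let $k\ge2$ and $\zeta=\nu+J$. By \eqref{gn2}, each product in \eqref{Dk} has $L^2$ norm $\lesssim\|\psi\|_{L^\infty}^{m+2}E_{k-m}$. By \eqref{gn1} and $E_0\le1$, we have $\|\psi\|_{L^\infty}^mE_{k-m}\lesssim E_k$. Hence
\[
\tfrac{d}{dt}E_k^2\lesssim_k(1+\|\psi\|_{L^\infty}^2)E_k^2,\qquad \|\psi\|_{L^\infty}^2\lesssim E_2,
\]
uniformly in $\nu$. Letting $\nu\to0$ in the parabolic problem, as in \cite{DW}, gives a solution whose life span is bounded below in terms of $E_2$. The same estimate gives the continuation criterion. For uniqueness see \cite{McG}, and \cite{SW} for complete domains of bounded geometry. Finally, $\frac{d}{dt}E=-\int\langle\tau,J\tau\rangle=0$.
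\end{proof}

\section{Schr\"odinger maps in the caloric gauge}

From now on $u$ is a solution on $[0,T]$ as in Proposition~\ref{p:lwp}, with $\|du\|_{L^2}=\eps\le\eps_0$. Global regularity reduces to the following bound.

\begin{prop}[A priori estimate]\label{p:ap}
There is a constant $C(u_0)$, independent of $T$, such that $\int_0^T\|du\|_{L^\infty}^2\,dt\lesssim\eps^2T+C(u_0)$.
\end{prop}

In this section we set up the gauge in which it will be proved.

\subsection{The harmonic map heat flow}
Extend $u$ to $u(s,t,x)$ by solving $\p_su=\tau(u)$ with data $u(t,\cdot)$ at $s=0$. The length scale at heat time $s$, and the natural measure on heat times, are
\[
\ell(s)=\min\{\sqrt s,1\},\qquad dm(s)=\frac{ds}{\ell(s)^2},\qquad \theta(s)=\int_1^sdm .
\]
Thus $\theta(s)=\log s$ for $s\le1$ and $\theta(s)=s-1$ for $s\ge1$. We write $\ell$ for $\ell(s)$ when no confusion can arise. The next lemma is the small energy theory of \cite{St}, in the form we need.

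\begin{lem}\label{l:hf}
The heat flow exists for all $s\ge0$ and is smooth in $(s,t,x)$. For bounded $s$, all covariant derivatives of $\psi$ and $\psi_t$ are bounded in $L^2_x$, with bounds depending on the solution. For every $t$ and $k\le4$,
\begin{equation}\label{hf}
\|D^k\psi(s)\|_{L^2}+\ell\|D^k\psi(s)\|_{L^\infty}\lesssim\eps\ell^{-k},\qquad
\int_0^\infty\|\psi_s\|_{L^2}^2\,ds\le\eps^2 .
\end{equation}
\end{lem}

\begin{proof}
In $\R^L$ the flow is a semilinear heat equation. It has a local solution in $u(t)+H^k$ for all $k$, which depends smoothly on $t$ and continues as long as $\|\psi\|_{L^\infty}$ is bounded. The energy identity gives $E_0\le\eps$ and the last bound in \eqref{hf}.

Pair the equation \eqref{Dk}, for $\zeta=1$, with $D^k\psi$. Each nonlinear term is then a product of $m+4$ factors carrying $2k-m$ derivatives in total. Estimate each factor in $L^{m+4}$ by \eqref{gn1}, with top norm $E_{k+1}$. The exponents $\gamma$ add up to $2$, so the term is $\lesssim\eps^{m+2}E_{k+1}^2$. For $k\le6$ and small $\eps$ we get
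\[
\tfrac{d}{ds}E_k^2+E_{k+1}^2\lesssim E_k^2 .
\]
Induction on $k$, on intervals of length comparable to $\ell^2$, gives $E_k\lesssim\eps\ell^{-k}$. The $L^\infty$ bounds follow from \eqref{gn1}, and they imply global existence.
\end{proof}

Both $\psi_s$ and $\psi_t$ solve the linearized flow $D_s\phi=\mathcal L\phi$, where
\[
\mathcal L\phi=\De_D\phi+R(\phi,\psi^a)\psi_a .
\]
Define the parabolic cylinders and heat time intervals
\[
\CC_s^\rho(x)=[s-\rho^2\ell^2,s]\times B(x,\rho\ell),\qquad J_s=[s-\ell^2/4,s].
\]

\begin{lem}\label{l:lin}
Let $\phi$ be a smooth solution of $D_s\phi=\mathcal L\phi+G$, with $\phi$ and $G$ continuous in $s$ with values in $L^2_x$. For $0<s_0<s$,
\begin{equation}\label{kato}
|\phi(s)|\le e^{\de(\theta(s)-\theta(s_0))}e^{(s-s_0)\De}|\phi(s_0)|
+\int_{s_0}^se^{\de(\theta(s)-\theta(\s))}e^{(s-\s)\De}|G(\s)|\,d\s .
\end{equation}
For $\rho\in\{\frac1{16},\frac14\}$,
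\begin{equation}\label{int}
\sup_{\CC_s^\rho(x)}\sum_{k\le2}\ell^k|D^k\phi|\lesssim
\avg_{\CC_s^{2\rho}(x)}|\phi|+\ell^2\sup_{\CC_s^{2\rho}(x)}\big(|G|+\ell|DG|\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{hf} we have $|R(\phi,\psi^a)\psi_a|\lesssim\eps^2\ell^{-2}|\phi|$. For small $\eps$, Kato's inequality gives $(\p_s-\De)|\phi|\le\de\ell^{-2}|\phi|+|G|$, and \eqref{kato} follows by comparison.

For \eqref{int}, choose a unitary frame on the cylinder that is parallel in $s$ and radial on the top slice. Rescale the cylinder to unit size. By \eqref{hf}, the equation becomes a heat system whose lower order coefficients are bounded together with their first spatial derivatives. The local maximum estimate for the subsolution $|\phi|$ bounds $\sup|\phi|$. The interior $L^p$ estimates for $\phi$ and $\na\phi$ then bound two derivatives; see \cite{LSU}.
\end{proof}

Apply \eqref{kato} with $s_0=1$, and then \eqref{heat} and \eqref{int}. Together with \eqref{hf} this gives
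\begin{equation}\label{decay}
\|D^k\psi_s(s)\|_{L^2}+\ell\|D^k\psi_s(s)\|_{L^\infty}\lesssim\eps\ell^{-1-k}e^{-s/8},\qquad k\le2 .
\end{equation}
In the same way $\psi_t$, and the higher derivatives of $\psi_s$ and $\psi_t$, decay exponentially as $s\to\infty$, with constants depending on the solution. Hence $u(s,t,\cdot)$ converges smoothly to a harmonic map $Q$ that is \emph{independent of $t$}. It satisfies $E(Q)\le E(u_0)$, $|dQ|\lesssim\eps$, and $\|u(t)-Q\|_{L^2}\lesssim\eps$.

\subsection{Construction of the caloric gauge}
We first choose a frame at $s=\infty$. Define the weight
\[
\mu(x)=\int_{\Hp}\frac{|dQ(y)|^2}{\cosh d(x,y)}\,dy .
\]
The function $1/\cosh d$ belongs to $L^2\cap L^\infty$ and dominates its own first two derivatives. Therefore
\begin{equation}\label{mu}
\|\mu\|_{L^2}+\|\mu\|_{L^\infty}\lesssim\eps^2,\qquad|\na\mu|+|\De\mu|\lesssim\mu .
\end{equation}

\begin{lem}\label{l:Q}
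For $k\le2$ we have $|D^kdQ|^2\lesssim\mu$. There is a unitary frame $e_\infty$ along $Q$ whose connection form satisfies $|\na^kA^\infty|\lesssim\mu$ for $k\le2$.
\end{lem}

\begin{proof}
Since $Q$ is harmonic and $|dQ|\lesssim\eps$, interior estimates give
\begin{equation}\label{Qint}
|D^kdQ(z)|^2\lesssim\int_{B(z,1)}|dQ|^2,\qquad k\le2 .
\end{equation}
This proves the first claim.

Let $e_\infty$ be parallel along the geodesics issuing from a fixed point, and let $(r,\omega)$ be polar coordinates about that point. Write the curvature of $Q^*T\NN$ in this frame as $\kappa\,\sinh r\,dr\wedge d\omega$. Then
\[
A^\infty=\Big(\int_0^r\kappa(r',\omega)\frac{\sinh r'}{\sinh r}\,dr'\Big)\sinh r\,d\omega .
\]
The form $\sinh r\,d\omega$ has unit length, and $\sinh r'/\sinh r\le e^{r'-r}$. Also $|\kappa|\lesssim|dQ|^2$. By \eqref{Qint} and Fubini's theorem, at $x=(r,\omega)$,
\[
|A^\infty(x)|\lesssim\int_0^re^{r'-r}\int_{B((r',\omega),1)}|dQ|^2\,dy\,dr'
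\lesssim\int e^{-d(x,y)}|dQ(y)|^2\,dy\lesssim\mu(x).
\]

For $r\ge1$, differentiate the formula along the unit fields $\p_r$ and $(\sinh r)^{-1}\p_\omega$. This produces terms of the same type, with $\kappa$ replaced by $\na^j\kappa$, $j\le k$, and with bounded additional factors. For $r\le2$ the same is true of the formula $A_a^\infty(x)=\int_0^1\xi x^bF_{ba}(\xi x)\,d\xi$ in normal coordinates. Finally, $\na^j\kappa$ is expressed through covariant derivatives of $\kappa$ and derivatives of $A^\infty$ of order less than $j$. By induction it is bounded by the right side of \eqref{Qint}, and the claim follows.
\end{proof}

Each curve $s\mapsto u(s,t,x)$ has finite length and ends at $Q(x)$. The \emph{caloric gauge} is the unitary frame $e(s,t,x)$ obtained by parallel transport of $e_\infty(x)$ along this curve. In $\R^L$, parallel transport is a linear ODE with coefficients of size $|\psi_s|$. These decay exponentially together with their derivatives. Hence $e$ is smooth, it converges to $e_\infty$ with its derivatives, and
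\begin{equation}\label{frame}
|e(s)-e_\infty|\lesssim\int_s^\infty|\psi_s(\s)|\,d\s .
\end{equation}

From now on all sections are written in this frame, so that they are $\C^n$-valued. Then $D_s=\p_s$, $D_t=\p_t+A_t$ and $D_a=\na_a+A_a$, with $\mathfrak u(n)$-valued coefficients. We have $\p_s\psi_a=D_a\psi_s$ and $\p_sA_\alpha=F_{s\alpha}$. Writing $\psi^\infty$ for $dQ$ in the frame $e_\infty$, we obtain
\begin{equation}\label{rec}
\psi(s)=\psi^\infty-\int_s^\infty D\psi_s\,d\s,\quad
A_a(s)=A_a^\infty-\int_s^\infty F_{sa}\,d\s,\quad
A_t(s)=-\int_s^\infty F_{st}\,d\s .
\end{equation}
The letter $A$ without an index denotes the spatial part. From \eqref{hf}, \eqref{decay}, \eqref{mu} and Lemma~\ref{l:Q},
\begin{equation}\label{Abd}
|A|+\ell|\na A|\lesssim\eps\ell^{-1},\qquad\|A\|_{L^4_x}\lesssim\eps\ell^{-1/2}.
\end{equation}

\subsection{Dynamic equations}
As in \cite{LOS,LLOS}, we measure the failure of $u(s)$ to solve \eqref{sm} by the field $Z=\psi_t-i\psi_s$. Our main unknown is
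\[
v_s:=\ell(s)\,\psi_s(s).
\]

\begin{lem}\label{l:eq}
We have $Z|_{s=0}=0$, and
\begin{align}
D_sZ&=\mathcal LZ+G,& G&:=R(i\psi_s,\psi^a)\psi_a-iR(\psi_s,\psi^a)\psi_a,\label{Zeq}\\
(D_t-i\De_D)v_s&=f_s,& f_s&:=\ell\big(\De_DZ+R(\psi_t,\psi^a)\psi_a\big),\label{veq}\\
(\p_s-\De)\psi_s&=2A^a\na_a\psi_s+W\psi_s,& |W|&\lesssim\eps\ell^{-2}.\label{psieq}
\end{align}
\end{lem}

\begin{proof}
The initial condition is \eqref{sm}. Since $D_sZ=\mathcal L\psi_t-i\mathcal L\psi_s$ and $\De_D$ commutes with $i$, we get \eqref{Zeq}. Next, $D_t\psi_s=D_s\psi_t=\mathcal L\psi_t$, and inserting $\psi_t=i\psi_s+Z$ in $\De_D\psi_t$ gives \eqref{veq}. For \eqref{psieq}, expand $\mathcal L\psi_s$ and use \eqref{hf} and \eqref{Abd}.
\end{proof}

\section{The main estimate and outline of the strategy}\label{s:outline}

We describe the data by a frequency envelope. Let $\alpha(s)=\|v_s|_{t=0}\|_{L^2}$ and
\[
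c(s)=\int_0^\infty e^{-\de|\theta(s)-\theta(\s)|}\alpha(\s)\,dm(\s).
\]
If $\alpha\equiv0$, then $u_0$ is harmonic and there is nothing to prove. So we assume $c>0$.

By \eqref{hf} and \eqref{decay}, $\|\alpha\|_{L^2(dm)}\le\eps$ and $\alpha(s)\lesssim\eps e^{-s/8}$. Since $u_0\in\XX$, also $\alpha(s)\lesssim_{u_0}\sqrt s$. By \eqref{int}, $\alpha(s)\lesssim\avg_{J_s}\alpha$. It follows that
\begin{equation}\label{env}
\begin{gathered}
\alpha\lesssim c,\qquad c(\s)\le e^{\de|\theta(s)-\theta(\s)|}c(s),\qquad\|c\|_{L^2(dm)}\lesssim\eps,\\
c(s)\lesssim\eps e^{-\de s},\qquad c(s)\lesssim_{u_0}s^\de .
\end{gathered}
\end{equation}

We also need pointwise majorants for the solution. At each time $t$, set
\[
h_s(x)=\sup_{\CC_s^{1/4}(x)}\sum_{k\le2}\ell(s)^{k+1}|D^k\psi_s|,\qquad
\Psi=\int_0^\infty h_s\,dm(s),\qquad\Gamma=\mu^{1/2}+\Psi .
\]
By \eqref{int},
\begin{equation}\label{havg}
h_s(x)\lesssim\avg_{(\s,y)\in\CC_s^{1/2}(x)}|v_\s(y)| .
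\end{equation}

\begin{prop}\label{p:main}
On $[0,T]\times\Hp$, uniformly in $T$ and in $s>0$,
\[
\|h_s\|_S\lesssim c(s),\qquad\|\Psi\|_{L^4_{t,x}}\lesssim\eps .
\]
\end{prop}

The proof is a continuity argument. Let
\[
B=\max\Big\{1,\ \sup_{s>0}\frac{\|v_s\|_S}{c(s)}\Big\},\qquad b(s)=Bc(s),\qquad\eta=\eps^{1/2}.
\]
In Sections~\ref{s:par}--\ref{s:schr} we make the bootstrap assumption
\begin{equation}\label{boot}
B\le\eps^{-1/4},\qquad\|\Psi\|_{L^4_{t,x}}\le\eta .
\end{equation}
Implicit constants will not depend on $B$ or $T$. By \eqref{havg}, \eqref{mu} and \eqref{env},
\begin{equation}\label{basic}
\|h_s\|_S\lesssim b(s),\qquad\|\Gamma\|_Y\lesssim\eta,\qquad\|b\|_{L^\infty}+\|b\|_{L^2(dm)}\lesssim B\eps\le\eta .
\end{equation}
We will also use
\begin{equation}\label{schur}
\int_0^\infty\ell^{1/2}b\,dm\lesssim B\eps,\qquad
\iint_{s<\s}\Big(\frac{\ell(s)}{\ell(\s)}\Big)^{1/2}b(s)b(\s)\,dm(s)\,dm(\s)\lesssim(B\eps)^2 .
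\end{equation}
The first bound follows from $c(s)\lesssim\eps e^{-\de s}$. The second follows from Schur's test in the region $\s\le1$, and from the first bound in the region $\s\ge1$.

The rest of the paper is organized as follows.
\begin{itemize}
\item In Section~\ref{s:par} we use the heat flow to bound the forcing term $f_s$ in $N$.
\item In Section~\ref{s:bil} we prove the bilinear estimates and improve the bound on $\Psi$.
\item In Section~\ref{s:schr} we control the magnetic term and improve the bound on $B$.
\item In Section~\ref{s:proof} we close the bootstrap and prove the main results.
\end{itemize}

\section{Parabolic estimates}\label{s:par}

\begin{prop}\label{p:force}
For all $s>0$,
\[
\|\psi_t(s)\|_X\lesssim\ell^{-1}b(s),\qquad\|f_s\|_N\lesssim\eta^2b(s).
\]
\end{prop}

The proof uses the following pointwise bounds.

\begin{lem}\label{l:pt}
On $\CC_s^{1/8}(x)$ we have $|\psi|+\ell|D\psi|\lesssim\Gamma(x)$. At the point $(s,x)$ we have $|A|^2+|\na A|\lesssim\Gamma(x)^2$ and
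\begin{equation}\label{Apt}
|A|\lesssim\mu+\int_s^\infty\ell(\s)h_\s\Big(\mu^{1/2}+\int_\s^\infty h_{\s'}\,dm(\s')\Big)dm(\s).
\end{equation}
\end{lem}

\begin{proof}
Let $(s',y)\in\CC_s^{1/8}(x)$ and $\s\ge s'$. Then $(\s,y)\in\CC_\s^{1/4}(x)$, and $\mu(y)\lesssim\mu(x)$. By \eqref{rec} and Lemma~\ref{l:Q},
\begin{equation}\label{psipt}
|\psi(s',y)|\lesssim\mu(x)^{1/2}+\int_{s'}^\infty h_\s(x)\,dm(\s)\le\Gamma(x).
\end{equation}
Next, $\p_sD_b\psi_a=D_bD_a\psi_s+F_{sb}\psi_a$. At $(\s,y)$ this is $\lesssim\ell(\s)^{-3}h_\s(x)$, by \eqref{hf}. Integrating from $s'$ to $\infty$ gives the bound on $D\psi$.

We have $|F_{sa}|\lesssim\ell^{-1}h_s|\psi|$. Inserting \eqref{psipt} in \eqref{rec} gives \eqref{Apt}. Inserting $|\psi|\lesssim\eps\ell^{-1}$ instead gives $|A|\lesssim\Gamma$. Finally,
\[
|\na F_{sa}|\lesssim|D\psi_s||\psi|+|\psi_s||D\psi|+|\psi_s||\psi|(|\psi|+|A|)\lesssim\ell^{-2}h_s\Gamma,
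\]
so $|\na A|\lesssim\mu+\Psi\Gamma\lesssim\Gamma^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:force}]
Apply \eqref{kato} to $Z$ and let $s_0\to0$. The first term disappears because $\|Z(s_0)\|_{L^2}=O(s_0)$. Thus
\begin{equation}\label{Zdom}
|Z(s)|\le\int_0^se^{\de(\theta(s)-\theta(\s))}e^{(s-\s)\De}|G(\s)|\,d\s .
\end{equation}
Since $b$ varies slowly in the sense of \eqref{env}, and $2\de<\frac18$, we have
\begin{equation}\label{conv}
\int_0^se^{\de(\theta(s)-\theta(\s))}\frac{e^{-(s-\s)/8}}{(s-\s)^\gamma}\,\frac{b(\s)}{\ell(\s)^\beta}\,d\s\lesssim\ell(s)^{2-2\gamma-\beta}b(s)
\end{equation}
for $0\le\gamma\le\frac34$ and $0\le\beta\le\frac32$.

By \eqref{hf}, $\|\psi\|_{L^{8/3}_x}\lesssim\eps\ell^{-1/4}$. Hence $\|G\|_{L^1_x}\lesssim\eps^2\ell^{-3/2}\|v_s\|_{L^4_x}$ at each time. Use the $L^1\to L^4$ bound of \eqref{heat} in \eqref{Zdom}, and then \eqref{conv} with $(\gamma,\beta)=(\frac34,\frac32)$. This gives $\|Z(s)\|_X\lesssim\ell^{-1}b(s)$. The bound on $\psi_t=i\psi_s+Z$ follows.

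Next, by Lemma~\ref{l:pt} and \eqref{hf},
\begin{equation}\label{Gpt}
\sup_{\CC_s^{1/8}(x)}\big(|G|+\ell|DG|\big)\lesssim\ell^{-1}\Gamma(x)^2h_s(x).
\end{equation}
By \eqref{holder} and \eqref{basic}, the right side has $N$ norm $\lesssim\eta^2\ell^{-1}b(s)$. Now \eqref{Zdom}, the $L^{4/3}$ bound of \eqref{heat}, and \eqref{conv} with $(\gamma,\beta)=(0,1)$ give $\|Z(s)\|_N\lesssim\eta^2\ell\, b(s)$. Then \eqref{int} with $\rho=\frac1{16}$ and \eqref{Gpt} give
\[
\|\De_DZ(s)\|_N\lesssim\eta^2\ell^{-1}b(s).
\]
The remaining term of $f_s$ is bounded by $\ell\|\Gamma\|_Y^2\|\psi_t\|_X\lesssim\eta^2b(s)$.
\end{proof}

\section{Bilinear estimates}\label{s:bil}

\subsection{A covariant estimate}
This subsection is linear and gauge invariant. Let $V$ be a smooth section of a Hermitian bundle over $[0,T]\times\Hp$ with a unitary connection $D$. Assume that $V$, $D_tV$ and their spatial covariant derivatives are bounded in $L^2_x$. Write $F_{xx}$ and $F_{tx}$ for the spatial and the mixed components of the curvature, and set $f=(D_t-i\De_D)V$.

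\begin{defn}
Let $\beta>0$ and $0<\la\le1$. We call $V$ \emph{$(\beta,\la)$-controlled} if
\begin{gather*}
\big\||V|+\la|DV|\big\|_{L^\infty_tL^2_x\cap X}\le\beta,\\
\iint|f|\big(|V|+\la|DV|\big)+\la\iint\big(|F_{tx}||V|^2+|F_{xx}||V||DV|\big)\le\beta^2 .
\end{gather*}
\end{defn}

Changing $\la$ by a bounded factor changes $\beta$ by a bounded factor. In this subsection $\ell\in(0,1]$ is a free parameter. Define
\[
K_\ell(x,y)=\frac{\ell\cosh d(x,y)}{(\ell^2+\sinh^2d(x,y))^{3/2}},
\]
and let $K_\ell*$ be the integral operator with this kernel.

\begin{prop}\label{p:bil}
Let $0<\la\le\ell\le1$. Let $V$ be $(\beta,\la)$-controlled and let $V'$ be $(\beta',\ell)$-controlled, possibly in different bundles. Then
\begin{align}
\iint\big(K_\ell*|V'|^2\big)\,|DV|^2&\lesssim\frac{\beta^2\beta'^2}{\la\ell},\label{bil}\\
\sup_{y\in\Hp}\iint\frac{|DV(t,x)|^2}{\cosh d(x,y)}\,dx\,dt&\lesssim\frac{\beta^2}{\la}.\label{ls}
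\end{align}
\end{prop}

We need two lemmas. The first is the Morawetz identity.

\begin{lem}\label{l:mor}
Let $M=\Hp$ or $\Hp\times\Hp$. Let $U$ be a section over $[0,T]\times M$ with the regularity above, and let $(D_t-i\De_D)U=f$. Let $a$ be a smooth real function with $\na a$, $\Hess a$, $\na\De a$ and $\De^2a$ bounded. Then
\begin{align*}
\frac{d}{dt}\int_M\na^ja\,\operatorname{Im}\langle D_jU,U\rangle
={}&\int_M2\Hess a(DU,DU)-\tfrac12\De^2a\,|U|^2\\
&+\int_M\na^ja\,\big(\operatorname{Im}\langle F_{tj}U,U\rangle+2\operatorname{Re}\langle D^kU,F_{kj}U\rangle\big)\\
&+\int_M\operatorname{Im}\langle2\na^ja\,D_jU+\De a\,U,f\rangle,
\end{align*}
where $\Hess a(DU,DU)=\na^j\na^ka\,\operatorname{Re}\langle D_jU,D_kU\rangle$.
\end{lem}

\begin{proof}
Commuting $D_t$ with $D_j$ produces the term with $F_{tj}$. After one integration by parts, the other terms add up to $\int\operatorname{Im}\langle2\na^ja\,D_jU+\De a\,U,D_tU\rangle$. Insert $D_tU=i\De_DU+f$. The contribution of $i\De_DU$ is
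\[
\int\operatorname{Re}\big\langle D^kU,\ D_k(2\na^ja\,D_jU+\De a\,U)\big\rangle .
\]
Write $D_kD_jU=D_jD_kU+F_{kj}U$. The term with $D_jD_kU$ equals $\int\na a\cdot\na|DU|^2$, which cancels $\int\De a\,|DU|^2$. The term with $\na\De a$ equals $-\frac12\int\De^2a\,|U|^2$. The remaining terms are those displayed.
\end{proof}

The second lemma supplies the weight.

\begin{lem}\label{l:wt}
With $d=d(x,y)$, the function
\[
a(x,y)=\log\Big(\cosh d+\sqrt{\ell^2+\sinh^2d}\Big)
\]
is smooth on $\Hp\times\Hp$ and satisfies
\[
|\na a|\lesssim1,\qquad|\De a|\lesssim\ell^{-1},\qquad|\De^2a|\lesssim\ell^{-1}K_\ell,
\]
\begin{equation}\label{hess}
\Hess a(DU,DU)\ge\ell K_\ell\big(|D_xU|-|D_yU|\big)^2 .
\end{equation}
Moreover, $\int K_\ell(x,y)\,dy=2\pi$, $K_\ell\gtrsim\ell^{-2}$ for $d\le\ell$, and
\begin{equation}\label{K}
\ell|\na_xK_\ell|+\ell^2|\De_xK_\ell|\lesssim K_\ell .
\end{equation}
\end{lem}

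\begin{proof}
Put $z=\cosh d$ and $\varrho=(\ell^2+\sinh^2d)^{1/2}=(z^2-1+\ell^2)^{1/2}$. Then $\ell\le\varrho\le z\le\varrho/\ell$. Since $z$ is smooth on $\Hp\times\Hp$, so is $a$. As a function of $d$,
\[
a'=\frac{\sinh d}{\varrho},\qquad a''=\frac{\ell^2z}{\varrho^3}=\ell K_\ell,\qquad
\De_xa=\De_ya=\frac z\varrho+\frac{\ell^2z}{\varrho^3}.
\]
On functions of $z$, $\De_x=(z^2-1)\p_z^2+2z\p_z$. Using $z^2-1\le\varrho^2$ and $z\le\varrho/\ell$, we find
\begin{align*}
\De_x\frac z\varrho&=(1-\ell^2)\Big(\frac{3z(z^2-1)}{\varrho^5}-\frac{2z}{\varrho^3}\Big)=O\Big(\frac z{\varrho^3}\Big),\\
\De_x\frac z{\varrho^3}&=(z^2-1)\Big(\frac{15z^3}{\varrho^7}-\frac{9z}{\varrho^5}\Big)+\frac{2z}{\varrho^3}-\frac{6z^3}{\varrho^5}=O\Big(\frac z{\ell^2\varrho^3}\Big).
\end{align*}
This gives the bounds on $\De^2a$ and $\De_xK_\ell$. The bound on $\na_xK_\ell$, the lower bound, and the value of the integral are immediate from the formula for $K_\ell$.

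For \eqref{hess}, let $x\ne y$ and let $(\xi,\xi')$ be a tangent vector at $(x,y)$. Decompose $\xi$ and $\xi'$ in a parallel orthonormal frame along the geodesic joining the two points, with first vector tangent to it. The second variation formula for length gives
\[
\Hess a=a''(\xi_1-\xi_1')^2+\frac{a'}{\sinh d}\Big(\cosh d\,(\xi_2^2+\xi_2'^2)-2\xi_2\xi_2'\Big).
\]
The same formula holds for vector-valued components. Since $\cosh d\ge1$, the second term is at least $\frac z\varrho(|\xi_2|-|\xi_2'|)^2$, and $z/\varrho\ge a''$. The triangle inequality in $\R^2$ now gives \eqref{hess}. The case $x=y$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bil}]
Let $U(t,x,y)=V(t,x)\otimes_\C V'(t,y)$. It solves a covariant Schr\"odinger equation on $\Hp\times\Hp$, with forcing term $f\otimes V'+V\otimes f'$. The curvature of the product connection has no component mixing $x$ and $y$.

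Integrate Lemma~\ref{l:mor} in time, with the weight of Lemma~\ref{l:wt}. The boundary terms are $\lesssim\la^{-1}\beta^2\beta'^2$. The curvature terms in the $x$ directions and the terms containing $f$ are bounded by a constant times
\begin{multline*}
\sup_t\|V'\|_{L^2}^2\iint\big(|F_{tx}||V|^2+|F_{xx}||V||DV|+|f||DV|+\ell^{-1}|f||V|\big)\\
+\sup_t\big(\|V'\|_{L^2}\|DV'\|_{L^2}\big)\iint|f||V|\ \lesssim\ \la^{-1}\beta^2\beta'^2 .
\end{multline*}
The terms with $V$ and $V'$ exchanged obey the same bound, because $\la\le\ell$. By \eqref{hess},
\[
\Hess a(DU,DU)\ge\ell K_\ell\big(\tfrac12|DV|^2|V'|^2-|V|^2|DV'|^2\big).
\]
Therefore
\[
\ell\iint(K_\ell*|V'|^2)|DV|^2\lesssim\frac{\beta^2\beta'^2}\la+\frac1\ell\iint\Big(K_\ell*\big(|V'|^2+\ell^2|DV'|^2\big)\Big)|V|^2 .
\]
The operator $K_\ell*$ is bounded on $L^2$, uniformly in $\ell$. So the last integral is $\lesssim\beta^2\beta'^2$, by the $L^4_{t,x}$ bounds. This proves \eqref{bil}.

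For \eqref{ls}, apply Lemma~\ref{l:mor} on $\Hp$ to $V$, with the function $a$ of $d=d(\cdot,y)$ defined by $a'=\arctan(\sinh d)$. Then $a''=1/\cosh d$ and $a'\coth d\ge1/\cosh d$, so $\Hess a\ge1/\cosh d$. The function $\De a=a''+a'\coth d$ is smooth and bounded. For large $d$ it is a smooth function of $e^{-d}$ near $0$. Hence $|\De^2a|\lesssim1/\cosh d$. The left side of \eqref{ls} is therefore bounded by a constant times
\[
\la^{-1}\beta^2+\|1/\cosh d\|_{L^2}\|V\|_{L^2_tL^4_x}^2\lesssim\la^{-1}\beta^2 .\qedhere
\]
\end{proof}

\subsection{Application to the heat tension field}
We return to the convention $\ell=\ell(s)$. The section $v_s$ is $(Cb(s),\ell(s))$-controlled. Indeed, the first condition follows from \eqref{basic}. We have $|F_{tx}|\lesssim|\psi_t|\Gamma$ and $|F_{xx}|\lesssim\Gamma^2$. By \eqref{holder}, the second expression in the definition is therefore bounded by a constant times
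\[
\|f_s\|_N\|h_s\|_X+\big(\ell\|\psi_t\|_X\|\Gamma\|_Y+\|\Gamma\|_Y^2\big)\|h_s\|_X^2\lesssim\eta^2b(s)^2,
\]
where we used Proposition~\ref{p:force}.

Define weights
\[
g_\s=\avg_{\s'\in J_\s}K_{\ell(\s)}*|v_{\s'}|^2\quad(0<\s<\infty),\qquad g_\infty=\mu,
\]
and put $b(\infty)=\eps$, $\ell(\infty)=1$. By \eqref{havg} and Lemma~\ref{l:wt}, $h_\s^2\lesssim g_\s$ for finite $\s$. By \eqref{K} and \eqref{mu}, for all $\s\in(0,\infty]$,
\begin{equation}\label{g}
\ell(\s)|\na g_\s|+\ell(\s)^2|\De g_\s|\lesssim g_\s .
\end{equation}

\begin{cor}\label{c:bil}
Let $\s\in(0,\infty]$. If $V$ is $(\beta,\la)$-controlled and $\la\le\ell(\s)$, then
\begin{equation}\label{bil1}
\iint g_\s|DV|^2\lesssim\frac{\beta^2b(\s)^2}{\la\,\ell(\s)} .
\end{equation}
If $s$ is finite and $s\le\s$, then
\begin{equation}\label{bil2}
\iint g_\s h_s^2\lesssim\frac{\ell(s)}{\ell(\s)}\,b(s)^2b(\s)^2 .
\end{equation}
\end{cor}

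\begin{proof}
For finite $\s$, apply \eqref{bil} with $V'=v_{\s'}$ and average over $\s'\in J_\s$. For $\s=\infty$, integrate \eqref{ls} against $|dQ(y)|^2\,dy$. This proves \eqref{bil1}.

By \eqref{g}, $g_\s$ varies by a bounded factor on balls of radius $\ell(s)$. In view of \eqref{havg}, it suffices to prove \eqref{bil2} with $|v_s|$ in place of $h_s$. H\"older's inequality gives, for every $s'$,
\begin{equation}\label{crude}
\iint g_\s|v_{s'}|^2\lesssim b(s')^2b(\s)^2 .
\end{equation}
Here we use the $L^4_{t,x}$ norms if $\s<\infty$, and \eqref{mu} with the $L^2_tL^4_x$ norm if $\s=\infty$. Put $s_1=\ell(\s)^2$. If $s\ge s_1$, then $\ell(s)=\ell(\s)$ and \eqref{crude} is enough.

Let $s<s_1$. For $s'\in[s,s_1]$ set $P(s')=\iint g_\s|\psi_s(s')|^2$. The equation $D_s\psi_s=\mathcal L\psi_s$, together with \eqref{g} and \eqref{hf}, gives
\[
-P'(s')\le2\iint g_\s|D\psi_s(s')|^2+\Big(\frac C{s_1}+\frac\de{s'}\Big)P(s').
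\]
By \eqref{bil1} for $V=v_{s'}$, the integral on the right is $\lesssim s'^{-3/2}s_1^{-1/2}b(s')^2b(\s)^2$. Apply Gronwall's inequality backward from $s_1$, using \eqref{crude} at $s_1$ and $b(s')\le(s'/s)^\de b(s)$. We obtain
\[
P(s)\lesssim b(s)^2b(\s)^2\Big(\Big(\frac{s_1}s\Big)^{3\de}\frac1{s_1}+s_1^{-1/2}\int_s^{s_1}\Big(\frac{s'}s\Big)^{3\de}\frac{ds'}{s'^{3/2}}\Big)
\lesssim\frac{b(s)^2b(\s)^2}{\sqrt{ss_1}},
\]
because $3\de<\frac12$. Multiplying by $s$ finishes the proof.
\end{proof}

We can now improve the second bootstrap assumption. By \eqref{bil2}, the bound $h_\s^2\lesssim g_\s$, and \eqref{schur},
\begin{equation}\label{Psi}
\|\Psi\|_{L^4_{t,x}}^2\le2\iint_{s<\s}\|h_sh_\s\|_{L^2_{t,x}}\,dm(s)\,dm(\s)\lesssim(B\eps)^2 .
\end{equation}

\section{Analysis of the scalar Schr\"odinger equation}\label{s:schr}

\begin{prop}\label{p:B}
Under the assumption \eqref{boot}, $B\lesssim1+\eta B$.
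\end{prop}

Expanding \eqref{veq} in the caloric gauge gives
\begin{equation}\label{scalar}
(\p_t-i\De)v_s=\tilde f_s+2i\dv(Av_s),\qquad
\tilde f_s=f_s-A_tv_s-i(\dv A)v_s+iA^aA_av_s .
\end{equation}
The two terms on the right are estimated in the next lemma. In it, $\varphi$ is a $\C^n$-valued function, regarded as a section of the trivial bundle with the trivial connection.

\begin{lem}\label{l:mag}
We have $\|\tilde f_s\|_N\lesssim\eta^2b(s)$. If $\varphi$ is $(\beta,\ell(s))$-controlled, then
\begin{equation}\label{mag}
\iint|A(s)|\,|v_s|\,|\na\varphi|\lesssim\eta^2\beta\,b(s).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{rec} and Proposition~\ref{p:force},
\[
\|A_t(s)\|_{L^2_{t,x}}\lesssim\int_s^\infty\|\psi_s(\s)\|_{L^4_{t,x}}\|\psi_t(\s)\|_{L^4_{t,x}}\,d\s\lesssim\int_0^\infty b^2\,dm\lesssim\eta^2 .
\]
So $\|A_tv_s\|_{L^{4/3}_{t,x}}\lesssim\eta^2b(s)$. The last two terms of $\tilde f_s$ are $\lesssim\Gamma^2h_s$ by Lemma~\ref{l:pt}. Together with \eqref{holder} and Proposition~\ref{p:force}, this proves the first claim.

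Let $\la=\ell(s)$, and let $\|\cdot\|$ denote the $L^2_{t,x}$ norm. By \eqref{Apt}, the left side of \eqref{mag} is bounded by a constant times
\begin{multline}\label{magsum}
\|\mu^{1/2}v_s\|\,\|\mu^{1/2}\na\varphi\|\\
+\int_s^\infty\ell(\s)\|h_\s v_s\|\Big(\|\mu^{1/2}\na\varphi\|+\int_\s^\infty\|h_{\s'}\na\varphi\|\,dm(\s')\Big)dm(\s).
\end{multline}
Corollary~\ref{c:bil} gives
\begin{align*}
\|h_\s v_s\|&\lesssim\Big(\frac\la{\ell(\s)}\Big)^{1/2}b(s)b(\s),&
\|h_{\s'}\na\varphi\|&\lesssim\frac{\beta\,b(\s')}{(\la\,\ell(\s'))^{1/2}},\\
\|\mu^{1/2}v_s\|&\lesssim\la^{1/2}\eps\,b(s),&
\|\mu^{1/2}\na\varphi\|&\lesssim\la^{-1/2}\eps\beta .
\end{align*}
The powers of $\la$ cancel. Thus \eqref{magsum} is bounded by a constant times
\[
\beta\,b(s)\Big(\eps^2+\eps\int_0^\infty\ell^{1/2}b\,dm+\iint_{\s<\s'}\Big(\frac{\ell(\s)}{\ell(\s')}\Big)^{1/2}b(\s)b(\s')\,dm\,dm\Big),
\]
and \eqref{schur} gives \eqref{mag}.
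\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:B}]
Fix $s$, and put $\gamma=\ell(s)^2/4$ and $s_0=s-\gamma$. We first estimate $e^{\gamma\De}v_{s_0}$ by duality. Let $(r,p)$ be one of the four pairs defining $S$. Let $w\in C_c^\infty((0,T)\times\Hp;\C^n)$ have norm $1$ in $L^{r'}_tL^{p'}_x$. Solve
\[
(\p_t-i\De)\varphi_0=-w,\qquad\varphi_0(T)=0,
\]
and set $\varphi=e^{\gamma\De}\varphi_0$. By Theorem~\ref{t:str} and \eqref{heat},
\[
\big\||\varphi|+\ell|\na\varphi|\big\|_S\lesssim1 .
\]
The forcing term of $\varphi$ is $-e^{\gamma\De}w$, whose $L^{r'}_tL^{p'}_x$ norm is at most $1$. Hence $\varphi$ is $(C,\ell(s_0))$-controlled. By \eqref{scalar}, with all quantities taken at heat time $s_0$,
\[
\iint\langle e^{\gamma\De}v_{s_0},w\rangle=\int_{\Hp}\langle v_{s_0},\varphi\rangle\Big|_{t=0}
+\iint\langle\tilde f_{s_0},\varphi\rangle-2i\iint\langle A^av_{s_0},\na_a\varphi\rangle .
\]
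Lemma~\ref{l:mag} and \eqref{env} now give
\[
\|e^{\gamma\De}v_{s_0}\|_S\lesssim c(s)+\eta^2b(s).
\]

To return to $v_s$, apply Duhamel's formula to \eqref{psieq}:
\[
\psi_s(s)=e^{\gamma\De}\psi_s(s_0)+\int_{s_0}^se^{(s-\s)\De}\big(2A^a\na_a\psi_s+W\psi_s\big)(\s)\,d\s .
\]
By \eqref{Abd}, the expression in parentheses is $\lesssim\eps\ell^{-3}h_\s$. So the integral has $S$ norm $\lesssim\eps\ell^{-1}b(s)$. We conclude that $\|v_s\|_S\lesssim c(s)+\eta\,b(s)$. Divide by $c(s)$ and take the supremum over $s$.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Regard $B$ and $\|\Psi\|_{L^4}$ as functions of the right endpoint $T'\in[0,T]$ of the time interval. By Lemma~\ref{l:hf}, \eqref{decay} and \eqref{havg},
\[
\|h_s\|_{L^\infty_tL^p_x}\le C_u\min\{\sqrt s,e^{-s/8}\},\qquad2\le p\le\infty,
\]
with a constant depending on the solution on $[0,T]$. On the other hand, $c(s)\ge c(1)e^{-\de|\theta(s)|}$. Hence $\|v_s\|_S/c(s)$ tends to $0$ as $s\to0$ and as $s\to\infty$, uniformly in $T'$, and the integral defining $\Psi$ converges in $L^\infty_tL^4_x$. It follows that $B$ and $\|\Psi\|_{L^4}$ are finite and continuous in $T'$.

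At $T'=0$ we have $B\lesssim1$ and $\|\Psi\|_{L^4}=0$. Whenever \eqref{boot} holds, Proposition~\ref{p:B} gives $B\lesssim1$, and then \eqref{Psi} gives $\|\Psi\|_{L^4}\lesssim\eps$. For small $\eps$ these bounds strictly improve \eqref{boot}. They therefore hold up to time $T$, and \eqref{basic} gives the bound on $h_s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ap}]
By \eqref{havg}, $\|h_s\|_{L^2_tL^\infty_x}\lesssim\ell^{-2/q}c(s)$. Since $1/q<\de$, \eqref{env} gives
\[
\|\Psi\|_{L^2_tL^\infty_x}\lesssim\int_0^\infty\ell^{-2/q}c\,dm\lesssim_{u_0}1 .
\]
By \eqref{rec}, $|du|\lesssim|dQ|+\Psi\lesssim\eps+\Psi$ at $s=0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We treat positive times; negative times are symmetric. Propositions~\ref{p:lwp} and~\ref{p:ap} show that the solution is global. Consequently all estimates of Sections~\ref{s:outline}--\ref{s:schr} hold on $[0,\infty)$, with $b\lesssim c$. At $s=0$ we have, in $\R^L$,
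\begin{equation}\label{split}
du-dQ=e\,(\psi-\psi^\infty)+(e-e_\infty)\psi^\infty .
\end{equation}
By \eqref{rec} and \eqref{frame}, this is $\lesssim\Psi$. This proves \eqref{L4}. We prove \eqref{scat} in three steps.

\smallskip
\noindent\textbf{Step 1: Scattering at a fixed heat time.}
Fix $s>0$ and $\gamma\in(0,1]$. For $\|\varphi_0\|_{L^2}=1$, the function $\varphi=e^{\gamma\De}e^{it\De}\varphi_0$ is $(C_\gamma,\ell(s))$-controlled. Pairing \eqref{scalar} with $\varphi$ on $[t_1,t_2]$ gives
\begin{multline*}
\big|\big\langle e^{\gamma\De}\big(e^{-it_2\De}v_s(t_2)-e^{-it_1\De}v_s(t_1)\big),\varphi_0\big\rangle_{L^2}\big|\\
\lesssim_\gamma\|\tilde f_s\|_{N([t_1,\infty))}+\int_{t_1}^\infty\!\!\int_{\Hp}|A||v_s||\na\varphi| .
\end{multline*}
The first term on the right tends to $0$ as $t_1\to\infty$, since the time exponents in $N$ are finite. For the second, use \eqref{magsum} with the norms of $\mu^{1/2}v_s$ and $h_\s v_s$ restricted to $t\ge t_1$. By dominated convergence it tends to $0$, uniformly in $\varphi_0$. Thus $e^{\gamma\De}e^{-it\De}v_s(t)$ converges in $L^2$ as $t\to\infty$.

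By \eqref{decay} and \eqref{Abd}, $v_s(t)$ is bounded in $H^2$ and in $W^{1,\infty}$, uniformly in $t$. Letting $\gamma\to0$ and interpolating, we find that $e^{-it\De}\psi_s(s,t)$ converges in $H^1$. By the remark after Theorem~\ref{t:str}, $\|\psi_s(s,t)\|_{L^4}\to0$. By interpolation, $\|\psi_s(s,t)\|_{L^\infty}\to0$ as well.

\smallskip
\noindent\textbf{Step 2: Integration in the heat time.}
By Proposition~\ref{p:main}, \eqref{havg} and \eqref{Abd}, uniformly in $t$,
\[
\|\psi_s(s)\|_{H^1}+\|\psi_s(s)\|_{L^\infty}+\|A(s)\psi_s(s)\|_{L^2}\lesssim\ell^{-2}c(s).
\]
The right side is integrable in $s$, by \eqref{env}. For fixed $s$ we also have $\|A\psi_s\|_{L^2}\le\|A\|_{L^4}\|\psi_s\|_{L^4}\to0$. Set $\Phi(t)=-\int_0^\infty\psi_s(s,t)\,ds$. Dominated convergence shows that, as $t\to\infty$, $e^{-it\De}\Phi(t)$ converges in $H^1$ to some $\varphi_+$, and
\[
\int_0^\infty\big(\|\psi_s\|_{L^\infty}+\|A\psi_s\|_{L^2}\big)\,ds\to0 .
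\]
In particular $\|u(t)-Q\|_{L^\infty}\to0$. By \eqref{frame}, also $\sup_s\|e(s,t)-e_\infty\|_{L^\infty}\to0$.

\smallskip
\noindent\textbf{Step 3: Return to the map.}
We have $u(t)-Q=-\int_0^\infty e\,\psi_s\,ds$. By Step 2,
\[
u(t)-Q=e_\infty\Phi(t)+o_{L^2}(1).
\]
By \eqref{rec}, $\psi(0,t)-\psi^\infty=\na\Phi(t)-\int_0^\infty A\psi_s\,ds$. Then \eqref{split} gives
\[
du(t)-dQ=e_\infty\na\Phi(t)+o_{L^2}(1).
\]
Finally, in $\R^L$ we have $|de_\infty|\lesssim|A^\infty|+|dQ|\lesssim\mu^{1/2}$, which belongs to $L^4\cap L^\infty$. Since $\|\Phi(t)\|_{L^4}\to0$, the term $(de_\infty)\Phi(t)$ tends to $0$ in $L^2$. Thus $u(t)-Q-e_\infty\Phi(t)\to0$ in $H^1$. Multiplication by $e_\infty$ is bounded on $H^1$, so \eqref{scat} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:stab}]
If $2\eps_1\le\eps_0$, Theorem~\ref{t:main} applies to $u_0$ and produces a harmonic map $Q'$ with $w:=Q-Q'\in H^1$. By the small energy estimate for harmonic maps \cite{SU}, $|dQ|+|dQ'|\lesssim\eps_1$. Subtracting the two harmonic map equations in $\R^L$ gives $|\De w|\lesssim\eps_1(|w|+|\na w|)$. Pair this with $w$ and use $-\De\ge\frac14$. We get $\|\na w\|_{L^2}^2\lesssim\eps_1\|\na w\|_{L^2}^2$, so $Q'=Q$ when $\eps_1$ is small.

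Now let $w=u(t)-Q$. The vector $\De Q$ is normal to $\NN$ at $Q$, and the normal component of $w$ is $O(|w|^2)$. Hence
\[
E(u(t))-E(Q)=\tfrac12\|\na w\|_{L^2}^2+O(\eps_1^2)\|w\|_{L^2}^2\simeq\|w\|_{H^1}^2 .
\]
The left side does not depend on $t$, which proves the stability estimate.
\end{proof}

\end{document}
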